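\documentclass[11pt]{report}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[chapter]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\s}[1]{\mathsf{#1}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Universality for Betti Numbers of Hypertoric Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
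\maketitle

\begin{abstract}
Let $\M$ be a hypertoric orbifold, the hyperk\"ahler analogue of a toric
orbifold $\X$. When $\X$ is compact, its possible Betti numbers are described
by the $g$-theorem. The Betti numbers of $\M$ form the $h$-vector of a
rationally representable matroid, and it is an old problem to describe the
$h$-vectors of matroids. We show that no comparable description exists, even
in one fixed dimension.

For every sufficiently large $d$, recognizing the $h$-vectors of matroids of
rank $d$ is NEXP-complete. Thus, with no complexity-theoretic hypothesis,
there is neither a polynomial-time test nor a system of efficiently checkable
certificates. Recognizing the Betti numbers of hypertoric orbifolds of complex
dimension $2d$ is equivalent to Hilbert's tenth problem over $\Q$, and so is
undecidable by the recent negative solution of that problem. Both results
follow from a universality theorem, which says that the $d+1$ entries of an
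$h$-vector can force a prescribed plane configuration, of any size, to occur
as a minor.
\end{abstract}

\tableofcontents

\chapter{Introduction}

We first recall the spaces and the sets of integer vectors that will concern
us, and then state our results.

Nonzero vectors $a_1,\ldots,a_m\in\Z^d$ that span $\Q^d$ determine a
homomorphism of tori $T^m\to T^d$. Reducing $\C^m$ by its kernel at a generic
parameter gives a toric variety $\X$. The hyperk\"ahler reduction of $T^*\C^m$
is the \emph{hypertoric variety} $\M$, which has complex dimension $2d$
\cite{BD,HS}. We follow the conventions of Proudfoot's thesis
\cite[\S 3.1]{P}, and always take the parameter to be generic, so that these
varieties are orbifolds.

\medskip
\noindent{\bf Toric varieties.}
If $\X$ is compact and nonempty, its even Betti numbers form the $h$-vector of
a simplicial polytope. Stanley \cite{S2} deduced McMullen's conditions on this
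vector from the hard Lefschetz theorem, and Billera and Lee \cite{BL} showed
that they are sufficient. This is the $g$-theorem. For fixed $d$, it decides
whether a vector occurs in time polynomial in the number of its digits.

\medskip
\noindent{\bf Hypertoric varieties and matroids.}
For a matroid $M$ of rank $d$, let $f_i$ be the number of independent sets of
size $i$, and put $f_M(t)=\sum f_it^i$. The \emph{$h$-vector} of $M$ is defined
by
$$\sum_{i=0}^d h_it^i=\sum_{i=0}^d f_it^i(1-t)^{d-i}.$$
The odd Betti numbers of $\M$ vanish, and $(b_0,b_2,\ldots,b_{2d})$ is the
$h$-vector of the matroid of the vectors $a_i$; see \cite{HS} and
\cite[\S 3.3]{P}. Let $\cH_d\subseteq\Z^{d+1}$ be the set of $h$-vectors of
matroids of rank $d$, and let $\cH_d(K)$ be the subset coming from matroids
representable over a field $K$. The set of Betti vectors of hypertoric
varieties of complex dimension $2d$ is then
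$$\cB_d=\cH_d(\Q).$$

Many restrictions on these sets are known. The inequalities of Stanley
\cite{S1} and Chari \cite{Ch} were strengthened by Hausel and Sturmfels
\cite{HS}, who proved that the inequalities of the $g$-theorem hold for
rational matroids without coloops. Swartz \cite{Sw} removed the rationality
hypothesis, and Hausel \cite{Ha} gave a second proof modeled on the circle
action on $\M$. Log-concavity was proved by Huh \cite{Hu} in characteristic
zero and by Ardila, Denham, and Huh \cite{ADH} in general. Behind all of this
work is the following question, which is raised for matroids in \cite{Sw}, for
example.

\begin{problem}\label{problem}
Which vectors lie in $\cB_d$, and which lie in $\cH_d$?
\end{problem}

Stokes \cite{St} answers the question for $d=2$. Constantinescu, Kahle, and
Varbaro \cite{CKV} suggest that a general answer may be out of reach. We prove
that this is so, in a precise sense. All integers are written in binary, and
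NEXP denotes nondeterministic exponential time.

\begin{theorem}\label{hard}
There is a constant $d_0$ such that the following hold for each fixed
$d\geq d_0$.
\begin{enumerate}
\item Membership in $\cH_d$ is NEXP-complete under polynomial-time many-one
reductions. Every set lying between $\cB_d$ and $\cH_d$ is NEXP-hard, and
therefore is not in NP.
\item Membership in $\cB_d$ is Turing equivalent to Hilbert's tenth problem
over $\Q$, the problem of deciding whether an integer polynomial has a
rational zero.
\end{enumerate}
\end{theorem}

A recent preprint \cite{O} proves that Hilbert's tenth problem over $\Q$ is
undecidable. Together with part (2), this shows that \emph{no algorithm decides
whether $d+1$ given integers are the even Betti numbers of a hypertoric
variety of complex dimension $2d$}. Theorem \ref{hard} itself does not depend
on \cite{O}.

We deduce Theorem \ref{hard} from a structural result. By a
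\emph{configuration} we mean a simple matroid of rank three. It is specified by
the table of its \emph{collinearity relation}, which consists of the ordered
triples of distinct elements that are dependent. A class of configurations is
\emph{recognizable} if it is closed under isomorphism and membership in it is
in NP.

\begin{theorem}\label{main}
Let $\cK$ be a recognizable class of configurations which has representable
members of infinitely many sizes. There are an integer $d$ and a vector
$p=(p_0,\ldots,p_d)$ of integer-valued polynomials in one variable such that
the following hold for every $n\geq3$.
\begin{enumerate}
\item Every matroid of rank $d$ with $h$-vector $p(n)$ has an $n$-element minor
in $\cK$.
\item If some $n$-element member of $\cK$ is representable over an infinite
field $K$, then $p(n)\in\cH_d(K)$.
\end{enumerate}
\end{theorem}

The point is that $d$ does not depend on $n$. A bounded list of numbers must
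force an unbounded amount of structure on a matroid about which nothing else is
known. In Chapter \ref{frames} we show that near a certain extremal direction,
an $f$-vector forces the presence of long series classes, and thereby
determines the $f$-vectors of a whole family of contractions. These count the
coincidences among the rows of a table with a fixed number of columns. In
Chapter \ref{univ} we write a certificate of membership in $\cK$ into such a
table. We then add rows until the counts no longer depend on the certificate,
and show that the counts still force a certificate to exist. Chapter
\ref{conseq} contains the proof of Theorem \ref{hard} and some further
consequences.

The closest earlier results concern polytopes. Sj\"oberg and Ziegler \cite{SZ}
showed that certain sets of $f$-vectors have no semialgebraic description.
Nevo \cite{N1,N2} proposed computational complexity as the measure of such
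problems, and proved hardness results for flag vectors. The passage from
polynomial equations to configurations goes back to von Staudt, and we use it
in the form given by Sturmfels \cite{Stu,BS}. We also use Fagin's theorem
\cite{F}, which is closely related to the theorem of Jones and Selman on
spectra \cite{JS}. The idea of simulating logic by dependencies among the
columns of a table comes from database theory \cite{CV}, and has relatives in
the undecidability theorems of K\"uhne and Yashfe \cite{KY} and Li \cite{L}.
Our matroid terminology is that of \cite{Ox}.

\chapter{Framed matroids}\label{frames}

The goal of this chapter is to replace the $h$-vector by a richer invariant,
the profile of a matroid with a distinguished basis. Section \ref{series} shows
that suitable profiles can be stored in, and recovered from, a single
$h$-vector (Proposition \ref{decode}). Section \ref{agree} explains what the
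first coefficients of a profile count.

\section{Series classes and profiles}\label{series}

Fix a nonempty finite set $C$, whose elements we call \emph{columns}, and put
$\rho=|C|$.

\begin{definition}
A \emph{framed matroid} is a matroid $T$ on a set $R\sqcup\{e_c\mid c\in C\}$
in which the elements $e_c$ form a basis. The elements of $R$ are its
\emph{rows}. For $J\subseteq C$, write $e_J=\{e_c\mid c\in J\}$ and
$$T_J=\big(T/e_{C\smallsetminus J}\big)\big|R .$$
The \emph{profile} of $T$ is the family of polynomials $f_J=f_{T_J}$, indexed
by $J\subseteq C$.
\end{definition}

A matrix with column set $C$ defines a framed matroid, consisting of its rows
and the standard basis vectors. In this case $T_J$ is the matroid of the rows
restricted to the columns in $J$.

Let $(m_c)_{c\in C}$ be the numbers $(\rho+1)2^i$, $0\leq i<\rho$, in any
order. Put
$$d=\sum_{c\in C}m_c,\qquad g_c=(1+t)^{m_c}-t^{m_c},\qquad
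g=\prod_{c\in C}g_c .$$
Let $\widehat T$ be obtained from $T$ by replacing each $e_c$ with a set $Z_c$
of $m_c$ elements in series. It has rank $d$, and it is representable over every
field over which $T$ is. A set $I$ is independent in $\widehat T$ if and only
if $(I\cap R)\cup\{e_c\mid Z_c\subseteq I\}$ is independent in $T$. Hence, if
$f=(f_J)$ is the profile of $T$, then
\begin{equation}\label{Lambda}
f_{\widehat T}=\Lambda(f):=\sum_{J\subseteq C}f_J\prod_{c\in J}g_c
\prod_{c\notin J}t^{m_c}.
\end{equation}
This is an iteration of a standard formula for series classes; see
\cite[\S 2]{Sw}. We need the following converse.

\begin{proposition}\label{decode}
There is a constant $\delta>0$, depending only on $\rho$, with the following
property. Let $f=(f_J)_{J\subseteq C}$ be polynomials with $f_J(0)=1$ and
$\deg f_J\leq|J|$. Let $\lambda$ be the coefficient of $t^\rho$ in $f_C$, and
suppose that all of the other coefficients of all of the $f_J$ have absolute
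value at most $\delta\lambda$. Then every matroid $M$ of rank $d$ with
$f_M=\Lambda(f)$ has a framed minor with profile $f$.
\end{proposition}

\begin{lemma}\label{inj}
The linear map $\Lambda$ is injective on families of polynomials of degree at
most $\rho$.
\end{lemma}

\begin{proof}
If $f_J\neq0$, then the term of \eqref{Lambda} indexed by $J$ vanishes at $t=0$
to an order between $\sum_{c\notin J}m_c$ and $\rho+\sum_{c\notin J}m_c$. These
intervals are disjoint, so the nonzero terms cannot sum to zero.
\end{proof}

\begin{lemma}\label{flat}
There is an $\eps>0$ with the following property. If $M$ has rank $d$, and for
some $\lambda>0$ every coefficient of $f_M/\lambda-t^\rho g$ has absolute value
at most $\eps$, then $M$ has a flat $F$ of rank $\rho$ with $f_{M/F}=g$.
\end{lemma}

\begin{proof}
Consider a sequence of pairs $(M,\lambda)$ with $f_M/\lambda\to t^\rho g$. It
suffices to find the flat for all but finitely many terms. We have
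$f_\rho(M)\sim\lambda$, and $f_i(M)=o(\lambda)$ for $i<\rho$.

The average number of elements outside the closure of an independent set of
size $\rho$ is $(\rho+1)f_{\rho+1}(M)/f_\rho(M)$, which is bounded. We may
therefore choose flats $F$ of rank $\rho$ whose complements $Y$ have bounded
size. The number of independent sets that meet $F$ in fewer than $\rho$
elements is at most $2^{|Y|}\sum_{i<\rho}f_i(M)=o(\lambda)$. The other
independent sets are exactly the unions of a basis of $F$ and an independent
set of $M/F$. If $\beta$ is the number of bases of $F$, then
$$f_{\rho+j}(M)=\beta f_j(M/F)+o(\lambda)\qquad\text{for all }j\geq0 .$$
Taking $j=0$ gives $\beta\sim\lambda$, and it follows that $f_{M/F}\to g$. These
are integer polynomials of bounded degree, so they are eventually equal.
\end{proof}

The next lemma is a form of the known classification of Gorenstein matroid
complexes. We include the short proof.

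\begin{lemma}\label{circuits}
A loopless matroid $M'$ with $f_{M'}=g$ is a direct sum of circuits of sizes
$m_c$.
\end{lemma}

\begin{proof}
The rank of $M'$ is $\sum(m_c-1)$, and its $h$-polynomial is
$\prod_c(1+t+\cdots+t^{m_c-1})$. The last entry of its $h$-vector is thus $1$.
This entry is the value at $(1,0)$ of the Tutte polynomial of the dual of $M'$.
For any matroid, that value is zero if there is a loop, is positive otherwise,
and is unchanged by deleting parallel copies of an element. If a simple matroid
has an element that is not a coloop, deletion and contraction of that element
show that the value is at least $2$. Hence the dual of $M'$ is a direct sum of
parallel classes, and $M'$ is a direct sum of circuits, each of size at least
two.

The size of the largest circuit is the largest order of a root of unity at
which the $h$-polynomial vanishes. Dividing by the corresponding factor and
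repeating, we recover all of the sizes.
\end{proof}

\begin{proof}[Proof of \ref{decode}]
The coefficient $\lambda$ contributes $\lambda t^\rho g$ to $\Lambda(f)$. So for
small $\delta$, Lemmas \ref{flat} and \ref{circuits} give a flat $F$ of rank
$\rho$ such that $M/F$ is a direct sum of circuits $Z_c$ of sizes $m_c$. Any two
elements of $Z_c$ form a cocircuit of $M/F$, hence of $M$. They are therefore in
series in $M$.

Contract all but one element $e_c$ of each $Z_c$. The result is a matroid $T$
of rank $\rho$ on $F\sqcup e_C$, of which $M$ is a series extension. Let $f'_J$
enumerate, by size, the sets $I\subseteq F$ such that
$I\cup e_{C\smallsetminus J}$ is independent in $T$. The argument for
\eqref{Lambda} gives $f_M=\Lambda(f')$, so $f'=f$ by Lemma \ref{inj}. In
particular $f'_\emptyset=1$, which says that $e_C$ is a basis. Thus $T$ is
framed, with profile $f$.
\end{proof}

\section{Zeros and agreements}\label{agree}

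Now distinguish a column $\s O\in C$. Let $T$ be a framed matroid from which
all loops have been deleted, and let $N=|R|$, so that $N=[t]f_C$. Here $[t^j]$
denotes a coefficient. We assume in this section that
\begin{equation}\label{affine}
[t]f_{\{\s O\}}=[t]f_C .
\end{equation}
Then $B_r=\{r\}\cup e_{C\smallsetminus\{\s O\}}$ is a basis for every
$r\in R\cup\{e_{\s O}\}$.

For $c\neq\s O$, we say that $r,r'\in R\cup\{e_{\s O}\}$ \emph{agree in $c$} if
$r'$ is in the closure of $B_r\smallsetminus\{e_c\}$. This means that they are
equal or parallel in $T/e_{C\smallsetminus\{\s O,c\}}$, so it is an equivalence
relation. A row \emph{vanishes in $c$} if it agrees in $c$ with $e_{\s O}$. The
\emph{zero set} of a row and the \emph{agreement set} of a pair of rows are the
corresponding subsets of $C\smallsetminus\{\s O\}$. Pairs of rows are always
unordered and distinct. For a matrix whose column $\s O$ consists of ones, all
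of these words have their usual meanings.

\begin{lemma}\label{counts}
The number of rows with a given zero set, and the number of pairs with a given
agreement set, are universal polynomials in the coefficients of the profile.
\end{lemma}

\begin{proof}
Let $J\subseteq C\smallsetminus\{\s O\}$. By considering the fundamental circuit
of $r'$ with respect to $B_r$, we see that $r$ and $r'$ agree in every column of
$J$ if and only if $r'$ is in the closure of $B_r\smallsetminus e_J$. Hence
exactly $N-[t]f_J$ rows vanish throughout $J$, and exactly
$\binom N2-[t^2]f_{J\cup\{\s O\}}$ pairs agree throughout $J$. Now apply
inclusion-exclusion.
\end{proof}

\begin{lemma}\label{skew}
Let $J$ and $J'$ be disjoint sets of columns with $\s O\in J'$. A set of rows
that all agree throughout $J$ has the same rank in $T_{J\cup J'}$ as in
$T_{J'}$.
\end{lemma}

\begin{proof}
Let $r$ be one of the rows. In $T/e_{C\smallsetminus(J\cup J')}$ the set
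$\{r\}\cup e_{J'\smallsetminus\{\s O\}}\cup e_J$ is a basis, and the given rows
lie in the closure of $\{r\}\cup e_{J'\smallsetminus\{\s O\}}$. Contracting
$e_J$ does not change the restriction to this flat.
\end{proof}

\chapter{Universality}\label{univ}

In this chapter we prove Theorem \ref{main}, for a class $\cK$ that is fixed
throughout. Section \ref{logic} puts certificates of membership in a convenient
form, and Section \ref{tables} turns a certificate into a matrix. In Section
\ref{equalize} we enlarge the matrix until its profile depends only on $n$.
Section \ref{recover} shows that any framed matroid with this profile,
representable or not, contains a member of $\cK$.

\section{Certificates}\label{logic}

Fagin's theorem \cite{F} states that an isomorphism-closed class of finite
relational structures is in NP if and only if it is defined by an existential
second-order sentence. We use the following variant of a standard normal form.
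Write $[n]=\{1,\ldots,n\}$.

\begin{lemma}\label{normal}
There are finitely many relation symbols of positive arity, including a ternary
symbol $L$ and a binary symbol $S$, and a quantifier-free formula
$\psi(x_1,\ldots,x_q)$ in these symbols and equality, with the following
properties.
\begin{enumerate}
\item If $\psi$ holds at every tuple in a structure on a nonempty finite set
$D$, and if $|S|=|D|$, then $L$ is the collinearity relation of a member of
$\cK$.
\item Every member of $\cK$ on $[n]$ arises from such a structure in which $S$
is the cyclic successor relation $y'\equiv y+1\pmod n$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Fagin's theorem and Skolemization, the members of $\cK$ are the reducts of
the finite models of a universal sentence, which may contain function symbols.
Replace each function symbol $\varphi$ by a relation symbol $F(\bar x,y)$ for
its graph, using new universally quantified variables for the values of terms.
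This gives a universal sentence of the form ``if the new variables satisfy the
appropriate relations $F$, then the old formula holds.'' Suppose that it is
satisfied and that each $F$ is \emph{total}, meaning that every $\bar x$ has
some $y$ with $F(\bar x,y)$. Choosing one such $y$ for each $\bar x$ then gives
a model of the original sentence. So it remains to enforce totality.

Add symbols $<$ and $S$, the axioms for a linear order, and the universal axiom
$$S(y,y')\ \Rightarrow\ \big(y<y'\text{ and not }y<z<y'\big)\ \text{ or }\
y'\leq z\leq y .$$
This says that $S$ is contained in the cyclic successor relation of $<$, so the
two are equal when $|S|=|D|$. For each $F$, add a symbol $F'$ and the axioms
\begin{align*}
S(y,y')\text{ and }y'\leq y\ &\Rightarrow\ F'(\bar x,y),\\
S(y,y')\text{ and }F'(\bar x,y')\ &\Rightarrow\
F(\bar x,y')\ \text{ or }\ \big(y<y'\text{ and }F'(\bar x,y)\big).
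\end{align*}
Descending from the largest element of $D$ shows that these axioms make $F$
total. Conversely, if $F$ is the graph of $\varphi$, they are satisfied by
letting $F'(\bar x,y)$ mean $\varphi(\bar x)\leq y$. We take $\psi$ to be the
conjunction of the quantifier-free parts of all of these sentences.
\end{proof}

Increase $q$ so that it is at least $4$ and at least the arity of every symbol,
and put $k=2q$. Let $\Theta$ be the finite set of atomic formulas in
$x_1,\ldots,x_k$, including the equalities $x_i=x_j$. A tuple $\bar x\in D^k$
is \emph{active} if
$$x_1,x_2,x_3\text{ are distinct},\qquad x_4\in\{x_1,x_2,x_3\},\qquad
x_5=\cdots=x_k=x_1 .$$
Its \emph{sign} is $+$ if $L(x_1,x_2,x_3)$ holds, and $-$ otherwise. Each
ordered triple of distinct elements extends to exactly three active tuples.

By a \emph{model of size $n$} we will mean a structure on $[n]$ as in Lemma
\ref{normal}(2), together with a representation of its configuration over some
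infinite field $K$. By hypothesis, models exist for infinitely many $n$.

\section{The matrix of a model}\label{tables}

Our set $C$ consists of the columns
$$\s O,\quad \s U,\ \s V,\ \s W,\quad \s Y,\quad \s X_1,\ldots,\s X_k,\quad
\s B_\theta\ (\theta\in\Theta),\quad \s P,\ \s Q,\quad
\s A_\pm,\ \s G_\pm,\ \s H_\pm .$$
It does not depend on $n$, and it determines $\rho$, $d$, and $\delta$ as in
Section \ref{series}.

Suppose given a model. Since $K$ is infinite, we may place the configuration in
the affine plane over $K$. Apply an affine transformation whose six
coefficients are indeterminates, and call the resulting points $\pi_x$, for
$x\in[n]$. For $x\neq x'$, the four coordinates of $\pi_x$ and $\pi_{x'}$ are
algebraically independent over $K$. Choose further independent indeterminates
$\eta$, $\xi_{i,x}$, $\beta_\theta$, $\gamma_{x_1x_2x_3}$, and
$\gamma'_{x_1x_2x_3}$.

We form a \emph{point row} for each $x\in[n]$ and a \emph{tuple row} for each
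$\bar x\in[n]^k$, with the following entries. Every occurrence of $*$, in every
row and column, stands for a new indeterminate.
$$\renewcommand{\arraystretch}{1.2}
\begin{array}{c|l|l}
\text{columns}&\text{point row of }x&\text{tuple row of }\bar x\\ \hline
\s O&1&1\\
\s U,\s V,\s W&0,*,0&*,0,0\\
\s Y&\eta&\eta\\
\s X_i&\xi_{i,x}&\xi_{i,x_i}\\
\s B_\theta&0\text{ if $\theta$ is an equality or is }S(x_1,x_2),
 &0\text{ if $\theta$ is true at }\bar x,\\
 &*\text{ otherwise}&\beta_\theta\text{ otherwise}\\
\s P,\s Q&*,*&\pi_{x_4}\\
\s A_\sigma,\s G_\sigma,\s H_\sigma&*,*,*
 &0,\gamma_{x_1x_2x_3},\gamma'_{x_1x_2x_3}\text{ if $\bar x$ is active}\\
 &&\quad\text{with sign }\sigma,\text{ and }*,*,*\text{ otherwise}
\end{array}$$

The numbers of zeros and agreements in this matrix depend on the model. We
remove this dependence by adding decoy rows.

The \emph{type} of a pair of rows is $(Z,E)$, where $Z$ is the set of columns in
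which both vanish and $E$ is the set of columns other than $\s O$ in which they
have the same nonzero entry. The pair is \emph{linked} if $E\neq\emptyset$. Any
two tuple rows are linked, because of the column $\s Y$. Call a zero set
\emph{admissible} if it belongs to a tuple row in some model, and call a type
admissible if it belongs to a pair of tuple rows in some model. Here we allow
models of all sizes and over all infinite fields. There are finitely many
admissible types; let $\alpha$ be their number.

A \emph{copy} of a row, or of a pair of rows, is made by replacing each distinct
nonzero entry outside the column $\s O$ with a new indeterminate. Adding a copy
of a pair of tuple rows to our matrix creates exactly one new linked pair, of
the same type as the original. Adding a copy of a single row creates none. We
refer to tuple rows and their copies as \emph{data rows}.

Add copies of pairs of tuple rows, taken from any model, until each admissible
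type belongs to exactly $n^{2k}$ pairs of data rows. There are now at most
$(2\alpha+1)n^{2k}$ data rows. Then add copies of single tuple rows until each
admissible zero set belongs to exactly $(2\alpha+1)n^{2k}$ data rows. Call the
resulting matrix $T^0$.

\begin{lemma}\label{low}
The number of rows of $T^0$, and the coefficients of degree at most two in its
profile, are given by integer-valued polynomials in $n$ that do not depend on
the model.
\end{lemma}

\begin{proof}
By construction, the number of rows with each zero set is such a polynomial. We
claim that the same is true of the number of linked pairs of each type. For
pairs of data rows this also holds by construction. The $\binom n2$ pairs of
point rows all have the same type, and no point row is linked to a copy. The
type of the pair formed by the rows of $x$ and $\bar x$ depends only on the
equalities among $x,x_1,\ldots,x_k$ and on whether $x_2\equiv x_1+1$. An
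equality pattern with $s$ blocks occurs $n(n-1)\cdots(n-s+1)$ times. The
congruence holds in none of these cases if $x_1=x_2$, and in
$n\prod_{i=2}^{s-1}(n-i)$ of them otherwise. This proves the claim.

In any two rows of $T^0$, the distinct nonzero entries outside the column
$\s O$ are algebraically independent, and each occurs in only one column.
Consequently the two rows are dependent on a set $J$ of columns in exactly the
following two mutually exclusive cases.
\begin{enumerate}
\item One of them vanishes throughout $J$, or there is a single column of $J$
outside of which both vanish on $J$.
\item They are equal on $J$ and have at least two nonzero entries there.
\end{enumerate}
The first condition depends only on the two zero sets. The second implies that
the pair is linked, and depends only on its type. So the number of dependent
pairs in $T^0_J$ is a polynomial of the required kind. So is the number of
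loops, which depends only on zero sets.
\end{proof}

The lines of the configuration are recorded by triples of rows. For each sign
$\sigma$, put
$$J_\sigma=\{\s O,\s G_\sigma,\s H_\sigma,\s P\}.$$

\begin{lemma}\label{triples}
The matrix $T^0$ has the following two properties.
\begin{itemize}
\item[$(+)$] Every linear relation among three rows that holds on $J_+$ also
holds in the column $\s Q$.
\item[$(-)$] Any three rows are independent on $J_-\cup\{\s Q\}$.
\end{itemize}
\end{lemma}

\begin{proof}
Divide the rows into classes according to their restrictions to
$\{\s O,\s G_\sigma,\s H_\sigma\}$. Any three distinct restrictions are linearly
independent. A class is a single row, or the three rows of the active tuples
extending a triple of sign $\sigma$, or a copy of two such rows. In each case,
its entries in the column $\s P$ are distinct.

In a relation on $J_\sigma$ among three rows, the coefficients belonging to each
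class must sum to zero. If the relation is nontrivial and the rows are not all
in one class, it must therefore equate two rows of the same class, which the
column $\s P$ forbids. So the three rows come from the active tuples extending
some triple $(x_1,x_2,x_3)$ of sign $\sigma$. The relation is then unique up to
scale, and it holds in the column $\s Q$ if and only if
$\pi_{x_1},\pi_{x_2},\pi_{x_3}$ are collinear, that is, if and only if
$\sigma=+$.
\end{proof}

\section{Equalizing the profile}\label{equalize}

The higher coefficients of the profile of $T^0$ still depend on the model. We
will not compute them. Instead we move them, one at a time, to prescribed
values.

\begin{proposition}\label{canonical}
There is a family $f^{(n)}=(f^{(n)}_J)_{J\subseteq C}$ of polynomials in $t$,
whose coefficients are integer-valued polynomials in $n$, with the following
properties.
\begin{enumerate}
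\item For every $n\geq3$, the family $f^{(n)}$ satisfies the hypotheses of
Proposition \ref{decode}.
\item For every model of size $n$, one can add rows to $T^0$ to obtain a matrix
$T^1$ with profile $f^{(n)}$ that satisfies \eqref{affine}, $(+)$, and $(-)$.
The added rows vanish in no column, and agree in no column with any other row.
\end{enumerate}
\end{proposition}

\begin{proof}
For a matrix with $N$ rows, define integers $\nu_j(J)$, for $0\leq j\leq|J|$,
by
\begin{equation}\label{nu}
(1+t)^{-N}f_J\equiv\sum_{j=0}^{|J|}\nu_j(J)\,t^j\pmod{t^{|J|+1}} .
\end{equation}
Adding a \emph{generic row}, one made of new indeterminates, multiplies $f_J$
by $1+t$ modulo $t^{|J|+1}$. It therefore changes none of these integers. The
left side of \eqref{nu} is dominated coefficientwise by $(1-t)^{-2N}$, so
\begin{equation}\label{bound}
|\nu_j(J)|\leq(2N)^\rho .
\end{equation}

For $3\leq j\leq|J|$, a \emph{$(j,J)$-block} consists of $j-1$ generic rows and
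one more row, which equals their sum on $J$ and has new indeterminates in the
other columns. Any $j-1$ rows of the block have algebraically independent
entries. On a set $J'$ of at least $j$ columns, the whole block is dependent if
and only if $J'\subseteq J$. Thus every set of at most $j$ rows, other than the
block itself, behaves as though we had added $j$ generic rows. It follows that
adding the block leaves every $\nu_i(J')$ with $i<j$ unchanged, lowers
$\nu_j(J')$ by one if $J'\subseteq J$, and leaves the other $\nu_j(J')$
unchanged.

Call $(j,J)$ \emph{constrained} if $j=3$ and either
$$J_+\subseteq J\text{ and }\s Q\notin J,\qquad\text{or}\qquad
J_-\cup\{\s Q\}\subseteq J .$$
Call all other pairs with $3\leq j\leq|J|$ \emph{free}. A generic row creates no
relation among three rows on three or more columns. A block creates one only if
$j=3$, and then it is the defining relation of the block, which holds exactly on
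$J$. So generic rows and blocks for free pairs preserve $(+)$ and $(-)$. These
two properties imply that
\begin{equation}\label{constrained}
\nu_3(J)=\nu_3(J\cup\{\s Q\})\ \text{ if }J_+\subseteq J,\qquad
\nu_3(J)=0\ \text{ if }J_-\cup\{\s Q\}\subseteq J .
\end{equation}
Hence the constrained values of $\nu$ are determined by the free ones.

List the free pairs as $(j_1,I_1),\ldots,(j_u,I_u)$, in order of increasing $j$
and, for equal $j$, in order of decreasing size of the column set. Let $N_0$ be
the polynomial in $n$ that counts the rows of $T^0$, and define polynomials
$$w_s=(2N_{s-1})^\rho,\qquad N_s=N_{s-1}+2\rho\,w_s\qquad(1\leq s\leq u).$$
At the start of step $s$ the matrix has at most $N_{s-1}$ rows. By
\eqref{bound}, the current value of $\nu_{j_s}(I_s)+w_s$ lies between $0$ and
$2w_s$. Add that many $(j_s,I_s)$-blocks. Now $\nu_{j_s}(I_s)=-w_s$, there are
at most $N_s$ rows, and the values set at earlier steps are undisturbed.

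After step $u$, each $\nu_j(J)$ equals an integer-valued polynomial
$\nu^{(n)}_j(J)$ that does not depend on the model. For $j\leq2$ this is Lemma
\ref{low}, for free pairs we have just arranged it, and for constrained pairs it
follows from \eqref{constrained}. Choose a constant $c$ such that $N_u$ and all
of the $|\nu_j^{(n)}(J)|$ are at most $n^c$ for every $n\geq3$. For a constant
$\ell>c$, add generic rows until there are $N=n^\ell$ rows in all. This gives
$T^1$, whose profile is
$$f_J^{(n)}:=\text{the part of degree at most $|J|$ of }\
(1+t)^{N}\sum_{j}\nu^{(n)}_j(J)\,t^j .$$
This formula makes sense for every $n\geq 3$, whether or not a model of size $n$
exists. The statements in (2) about the added rows hold because any two of them
are generic over $T^0$.

Finally, $\nu_0^{(n)}(J)=1$, so the coefficient of $t^\rho$ in $f^{(n)}_C$ is
$\binom N\rho+O(n^cN^{\rho-1})$. All of the other coefficients are
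$O(n^cN^{\rho-1})$, and the implied constants depend only on $\rho$. Since
$n^c/N\leq3^{c-\ell}$, a sufficiently large $\ell$ gives (1) for all $n\geq3$ at
once.
\end{proof}

\section{Recovering a configuration}\label{recover}

\begin{proposition}\label{sound}
Let $n\geq3$. Every framed matroid $T$ with profile $f^{(n)}$ has an
$n$-element minor in $\cK$.
\end{proposition}

Delete the loops of $T$, and let $N$ be the number of remaining rows. We begin
by transferring to $T$ some properties of the matrices $T^1$. Let $Z_0$ be the
zero set of the point rows of Section \ref{tables}. In $T$, a \emph{point row}
will mean a row with zero set $Z_0$, and a \emph{data row} will mean a row with
admissible zero set. A pair is \emph{mixed} if it consists of one row of each
kind.

\begin{lemma}\label{transfer}
The framed matroid $T$ satisfies \eqref{affine} and the following.
\begin{enumerate}
\item[(a)] Every row with nonempty zero set is a point row or a data row. There
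are $n$ point rows.
\item[(b)] Two rows that agree in $\s W$ both vanish in $\s W$.
\item[(c)] Two rows that agree in $\s U$ agree in $\s Y$, and agree in none of
the columns $\s X_i$.
\item[(d)] Exactly $n^{k+1}$ mixed pairs agree in $\s Y$. For each $i$, exactly
$n^k$ of these agree in $\s X_i$. Exactly $n^k$ of them agree in
$\s B_{S(x_1,x_2)}$.
\item[(e)] A mixed pair that agrees in $\s X_i$ agrees in $\s X_j$ if and only
if it agrees in $\s B_{x_i=x_j}$.
\item[(f)] Suppose that two rows agree in $\s V$. Then:
\begin{itemize}
\item they do not agree in all of the columns $\s X_i$;
\item if they agree in $\s X_i$ for every variable $x_i$ of $\theta$, they agree
in $\s B_\theta$;
\item if they agree in $\s X_4$, they agree in $\s P$ and $\s Q$;
\item if they agree in $\s X_1,\s X_2,\s X_3$, and $\s A_\sigma$, they agree in
$\s G_\sigma$ and $\s H_\sigma$.
\end{itemize}
\item[(g)] Three rows that are dependent in $T_{J_+}$ are dependent in
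$T_{J_+\cup\{\s Q\}}$. Any three rows are independent in
$T_{J_-\cup\{\s Q\}}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each statement holds for every matrix $T^1$. For (a)--(e), this is read off
from the table in Section \ref{tables}, since no copy agrees with a point row
in $\s Y$ or $\s X_i$. Statement (f) is clear for two tuple rows, hence for a
copy of such a pair, and any other two rows that agree in $\s V$ agree in no
column $\s X_i$. Statement (g) follows from $(+)$ and $(-)$.

We claim that each statement, given the ones before it, is equivalent to a
system of polynomial equations in $n$ and the coefficients of the profile. This
is obvious for \eqref{affine}, and it follows from Lemma \ref{counts} for (a),
(c), and (f). Statement (b) says that the number of pairs agreeing in $\s W$ is
$\binom z2$, where $z$ is the number of rows vanishing in $\s W$. Among the
columns $\s U,\s V,\s W$, a point row vanishes exactly in $\s U$ and $\s W$, and
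a data row exactly in $\s V$ and $\s W$. So, given (a) and (b), a pair is mixed
if and only if it agrees in $\s W$ but in neither $\s U$ nor $\s V$. Lemma
\ref{counts} therefore covers (d) and (e) as well. Rows that are independent in
$T_J$ remain independent when $J$ is enlarged, so (g) is equivalent to
$$[t^3]f_{J_+}=[t^3]f_{J_+\cup\{\s Q\}}\qquad\text{and}\qquad
[t^3]f_{J_-\cup\{\s Q\}}=\binom N3 .$$

Substituting $f^{(n)}$ into these equations gives polynomial equations in $n$
alone. They hold whenever a model of size $n$ exists, hence for infinitely many
$n$, hence for all $n$.
\end{proof}

\begin{proof}[Proof of \ref{sound}]
Let $D$ be the set of point rows, so that $|D|=n$. By (c) they all agree in
$\s Y$, and by (d) exactly $n^k$ data rows agree with them in $\s Y$. Call these
data rows \emph{genuine}. For each $i$, a genuine row agrees in $\s X_i$ with at
most one point row, by (c), and hence with exactly one, by (d). This assigns to
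each genuine row a label in $D^k$, and two genuine rows agree in $\s X_i$ if and
only if their labels have the same $i$th coordinate. Any two data rows agree in
$\s V$, so (f) applies to them. It shows that the labels are distinct, and so
every $\bar x\in D^k$ is the label of a unique genuine row $r_{\bar x}$.

Say that $\theta\in\Theta$ is \emph{marked} at $\bar x$ if $r_{\bar x}$ vanishes
in $\s B_\theta$. By (f), this depends only on the coordinates of $\bar x$ that
occur in $\theta$. Point rows vanish in $\s B_{x_i=x_j}$, so applying (e) to
$r_{\bar x}$ and the point row $x_i$ shows that an equality is marked if and
only if it is true. We make $D$ into a structure as follows. For a relation
symbol $\Gamma$ of arity $s$, declare $\Gamma(y_1,\ldots,y_s)$ to hold if the
formula $\Gamma(x_{q+1},\ldots,x_{q+s})$ is marked at the tuples with
$(x_{q+1},\ldots,x_{q+s})=(y_1,\ldots,y_s)$.

We claim that a formula $\theta=\Gamma(x_{i_1},\ldots,x_{i_s})$ in the first $q$
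variables is marked at $\bar x$ if and only if it is true at $\bar x$. Neither
condition involves the last $q$ coordinates, so we may assume that
$x_{q+l}=x_{i_l}$ for $1\leq l\leq s$. These equalities are then marked. The
zero set of $r_{\bar x}$ is admissible, so the formulas marked at $\bar x$ are
exactly those that are true at some tuple in some model. It follows that
$\theta$ is marked if and only if $\Gamma(x_{q+1},\ldots,x_{q+s})$ is marked,
which is the claim.

The formula $\psi$ is a Boolean combination of atomic formulas in the first $q$
variables, and it holds at every tuple of every model. By admissibility and the
claim, it holds at every tuple in $D$. In the same way, $r_{\bar x}$ vanishes in
$\s A_\sigma$ whenever $\bar x$ is active with sign $\sigma$. The last count in
(d) reads $n\cdot|S|\cdot n^{k-2}=n^k$, so $|S|=n$. By Lemma \ref{normal}, $L$
is the collinearity relation of a configuration $\Pi\in\cK$ on $D$.

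It remains to find $\Pi$ inside the minor $T'=T_{\{\s O,\s P,\s Q\}}$. By (f),
genuine rows whose labels have the same fourth coordinate are parallel in $T'$.
For each $x\in D$, choose a genuine row $s_x$ with fourth coordinate $x$. Let
$x_1,x_2,x_3\in D$ be distinct, and consider the rows of the three active tuples
that extend this triple. In $T'$ they are equal or parallel to
$s_{x_1},s_{x_2},s_{x_3}$. If their sign is $\sigma$, then by (f) they agree in
$\s G_\sigma$ and $\s H_\sigma$. Lemma \ref{skew} now gives two facts. Their
rank in $T_{J_\sigma}$ equals their rank in $T_{\{\s O,\s P\}}$, which is at
most two. Their rank in $T_{J_\sigma\cup\{\s Q\}}$ equals their rank in $T'$.
By (g), they are dependent in $T'$ if $\sigma=+$, and independent if
$\sigma=-$.

Thus $\Pi$ and the restriction of $T'$ to $\{s_x\mid x\in D\}$ have the same
independent triples. Since $\Pi$ has rank three and $T'$ has rank at most
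three, they have the same bases.
\end{proof}

\begin{proof}[Proof of \ref{main}]
The polynomial $\Lambda(f^{(n)})$ has degree at most $d$ in $t$. Let $p(n)$ be
the $h$-vector associated to it in rank $d$. Its entries are integer-valued
polynomials in $n$. A matroid of rank $d$ with $h$-vector $p(n)$ has a framed
minor with profile $f^{(n)}$, by Propositions \ref{canonical}(1) and
\ref{decode}. Part (1) now follows from Proposition \ref{sound}.

Under the hypothesis of part (2), there is a model of size $n$ over $K$.
Proposition \ref{canonical} gives a matrix $T^1$ with profile $f^{(n)}$, whose
entries are polynomials over $K$ in finitely many indeterminates. Since $K$ is
infinite, we can specialize the indeterminates to elements of $K$ so that every
nonzero minor of the matrix remains nonzero. The framed matroid $T^1$ is
therefore representable over $K$, and so is its series extension. By
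\eqref{Lambda}, the series extension has $h$-vector $p(n)$.
\end{proof}

\begin{remark}\label{larger}
Theorem \ref{main} remains true if we increase $d$ and append zeros to $p$.
Indeed, adding a coloop appends a zero to the $h$-vector, and a matroid whose
$h$-vector ends in zero has a coloop (see the proof of Lemma \ref{circuits}).
\end{remark}

\chapter{Betti numbers}\label{conseq}

We now apply Theorem \ref{main} to particular classes of configurations.
Section \ref{recog} proves Theorem \ref{hard}. Section \ref{geom} discusses the
role of orbifold singularities, and what happens if one fixes $b_2$ instead of
the dimension.

\section{The recognition problem}\label{recog}

\begin{corollary}\label{spectra}
Let $A$ be an infinite set of integers $n\geq3$, for which membership of $n$ can
be verified nondeterministically in time polynomial in $n$. There are an
integer $d$ and a polynomial map $p:\Z\to\Z^{d+1}$ such that, for all $n\geq3$,
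$$n\in A\iff p(n)\in\cB_d\iff p(n)\in\cH_d .$$
\end{corollary}

\begin{proof}
The uniform matroids $U_{3,n}$ with $n\in A$ form a recognizable class, and all
of them are representable over $\Q$. Apply Theorem \ref{main}.
\end{proof}

\begin{example}
There is a polynomial map $p$ such that, for $n\geq 3$, the vector $p(n)$ is the
Betti vector of a hypertoric variety if and only if $n$ is prime. There is
another for which this happens if and only if a projective plane of order $n$
exists.
\end{example}

\begin{corollary}\label{fields}
There are an integer $d$ and an algorithm that assigns to each configuration
$\Pi$ a vector $h^\Pi\in\Z^{d+1}$ such that, for every infinite field $K$,
$$h^\Pi\in\cH_d(K)\iff\Pi\text{ is representable over }K .$$
\end{corollary}

\begin{proof}
Encode a configuration on $[s]$ by the integer whose binary expansion is a $1$
followed by the $s^3$ bits of its collinearity table. For $n\geq3$, let $\Pi_n$
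be the configuration encoded by $n$, or $U_{3,3}$ if there is none. It has at
most $n$ elements. Let $\Pi_n^+$ be obtained from it by free extensions, so as
to have exactly $n$ elements. A plane over an infinite field is not a finite
union of lines, so $\Pi_n$ and $\Pi_n^+$ are representable over the same
infinite fields.

The configuration $\Pi_n^+$ can be written down in time polynomial in $n$. The
configurations isomorphic to some $\Pi_n^+$ therefore form a recognizable class,
with one isomorphism type of each size $n\geq3$. Infinitely many of them are
uniform, hence representable. Let $p$ be given by Theorem \ref{main}. Since
representability passes to minors, $p(n)\in\cH_d(K)$ if and only if $\Pi_n$ is
representable over $K$. We put $h^\Pi=p(n)$, where $n$ encodes $\Pi$.
\end{proof}

\begin{proof}[Proof of \ref{hard}]
By Remark \ref{larger}, each of the two hardness statements need only be proved
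for one value of $d$.

A loopless matroid of rank $d$ with $h$-vector $h$ has $h_1+d$ elements. For
fixed $d$, we can guess its bases, check the exchange axiom, and compute its
$h$-vector in time polynomial in $h_1$. So $\cH_d$ is in NEXP. By padding, there
is an NEXP-complete language that is accepted in nondeterministic time
$2^{O(|w|)}$ on a binary word $w$. Let $n(w)$ be the integer with binary
expansion $11w$, and apply Corollary \ref{spectra} to the set of all $n(w)$ with
$w$ in the language. The map $w\mapsto p(n(w))$ is computable in polynomial
time. It sends the language into $\cB_d$, and its complement into the complement
of $\cH_d$. So every set between $\cB_d$ and $\cH_d$ is NEXP-hard. Such a set is
not in NP, because $\mathrm{NP}\neq\mathrm{NEXP}$ by the nondeterministic time
hierarchy theorem \cite{SFM}. This proves (1).

For (2) we use Sturmfels' theorem \cite{Stu} (see also \cite[Chapter 2]{BS})
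that Hilbert's tenth problem over $\Q$ reduces to deciding whether a matroid of
rank three is representable over $\Q$. Simplification does not affect
representability, so by Corollary \ref{fields} this reduces in turn to
membership in $\cB_d$. Conversely, given $h$, we can list the finitely many
loopless matroids of rank $d$ with $h$-vector $h$. Representability of each one
over $\Q$ is the solvability of a system of determinantal equations and
inequations. By introducing inverses and summing squares, we convert this system
into a single polynomial equation over $\Q$.
\end{proof}

\begin{example}
There are configurations that are representable over $\R$ but not over $\Q$,
such as the one of Perles, and others that are representable over $\C$ but not
over $\R$, such as the affine plane of order three. Corollary \ref{fields} gives
$$\cB_d\subsetneq\cH_d(\R)\subsetneq\cH_d(\C)$$
for all large $d$. So no list of conditions that is valid for the $h$-vectors of
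all real arrangements can characterize the Betti numbers of hypertoric
varieties. Nothing of this kind happens for toric orbifolds, since every
simplicial polytope can be perturbed to a rational one.
\end{example}

\section{Singularities and small $b_2$}\label{geom}

Theorem \ref{hard} has a geometric consequence: some Betti vectors can be
attained only by very singular varieties.

\begin{corollary}\label{orbifold}
Fix $d\geq d_0$. Given the undecidability theorem of \cite{O}, there is no
computable function $\phi$ such that every vector in $\cB_d$ is attained by a
hypertoric variety whose orbifold groups all have order at most $\phi(b_2)$.
\end{corollary}

\begin{proof}
A hypertoric variety of complex dimension $2d$ is defined by $b_2+d$ vectors
$a_i$. Each basis among them gives a torus-fixed point, whose orbifold group has
order equal to the absolute value of the determinant of that basis. Suppose that
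these determinants are bounded by $\phi(b_2)$. By Cramer's rule, the coordinates
of all of the $a_i$ with respect to one such basis are then ratios of integers
bounded by $\phi(b_2)$. A finite search would thus decide membership in $\cB_d$,
contrary to Theorem \ref{hard}(2).
\end{proof}

\begin{remark}
Orbifolds cannot be replaced by manifolds in Theorem \ref{hard}. If $\M$ is
smooth, then in a suitable basis every $a_i$ has coordinates in $\{0,\pm1\}$.
For fixed $d$, the multiplicities of these finitely many vectors form a short
certificate, so the set of Betti vectors of smooth hypertoric varieties is in
NP.
\end{remark}

If the dimension is allowed to grow, a much simpler argument shows that
$b_2=3$ is already enough for undecidability. It uses duals of matroids with
parallel classes of prescribed sizes, whose $h$-vectors are studied in
\cite{CKV}.

\begin{proposition}\label{three}
Let $\Pi$ be a configuration on $[s]$. Replace each element $i$ by $2^i$
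parallel copies, and let $M$ be the dual of the result. Then $h_1(M)=3$, and up
to isomorphism $M$ is the only matroid without loops or coloops that has its
$h$-polynomial. In particular, this polynomial lists the even Betti numbers of a
hypertoric variety if and only if $\Pi$ is representable over $\Q$.
\end{proposition}

\begin{proof}
For a matroid without loops or coloops, the rank is the degree of the
$h$-polynomial and the corank is $h_1$. So $h_1(M)=3$, and any competitor $M'$
has corank three and $w=\sum2^i$ elements. The product $(1-t)^3\sum h_it^i$ is
the probability that the dual of $M'$ is still spanned after each element is
discarded with probability $t$. By M\"obius inversion on the flats of the dual,
it equals
$$1-\sum_{\ell}t^{w-|\ell|}+\sum_{x}(\deg x-1)\,t^{w-|x|}-\mu t^w .$$
Here $\ell$ runs over the flats of rank two, $x$ runs over the flats of rank
one, $\deg x\geq2$ is the number of $\ell$ that contain $x$, and $\mu>0$.

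In the dual of $M$ all flats have different sizes, so the coefficient of
$t^{w-2^i}$ is positive for each $i$. The dual of $M'$ must then have a parallel
class of size $2^i$ for each $i$, and these classes exhaust its elements. Its
flats are therefore identified by their sizes, and the displayed polynomial
determines them.
\end{proof}

Every matroid of corank at most two is representable over $\Q$, so the problem
is decidable for $b_2\leq2$.

\begin{remark}
We have made no attempt to minimize $d_0$, and our method gives a very large
value. It would be interesting to know the smallest $d$ for which $\cB_d$ is not
computable. Our results also leave open Stanley's conjecture \cite{S1} that the
$h$-vector of a matroid is a pure $O$-sequence, which proposes a necessary
condition rather than an answer to Problem \ref{problem}.
\end{remark}

\end{document}
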